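\documentclass[12pt,oneside]{article}

\usepackage{amsfonts,amsthm,amssymb,amsmath}

\title{Weakly Hyperbolic Actions of Higher Rank Lattices are Affine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathsf{m}}

\begin{document}
\maketitle

\begin{abstract}
We classify the $C^\infty$ volume preserving weakly hyperbolic actions of
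lattices in semisimple Lie groups with finite center and with all simple
factors of real rank at least two. On any closed connected manifold, such an
action is smoothly conjugate to an affine action on a double coset space
$\Lambda\backslash H/K$. If the fundamental group is amenable, or if some
element is Anosov, the manifold is an infranilmanifold.

For actions on tori, Schmidt obtained a continuous semiconjugacy to the linear
action, and he conjectured that it is always injective and that a smooth
classification holds. The theorem above gives the smooth classification. We
also prove that for $C^2$ actions the semiconjugacy is a $C^{1+\beta}$
diffeomorphism.
\end{abstract}

\section{Introduction}

This article is about the global rigidity of weakly hyperbolic actions, a class
introduced by Margulis and Qian \cite{MQ}. An action on a closed manifold $M$
is weakly hyperbolic if finitely many group elements act as partially
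hyperbolic diffeomorphisms whose stable bundles together span $TM$. Every
action with an Anosov element has this property. So do many actions with none,
such as the adjoint action of $\SL(3,\Z)$ on $\T^8$ and its action by
translations on a compact quotient of $\SL(3,\R)$. By a higher rank lattice we
mean a lattice in a connected semisimple Lie group $G$ with finite center, all
of whose simple factors have real rank at least two. Our main result,
Theorem~\ref{main}, states that \emph{every $C^\infty$ volume preserving weakly
hyperbolic action of a higher rank lattice on a closed connected manifold is
smoothly conjugate to an affine action on a double coset space
$\Lambda\backslash H/K$.} Nothing is assumed about the topology of $M$, and
neither a finite cover nor a finite index subgroup is needed. This carries out
Zimmer's program (see \cite{F}) for smooth weakly hyperbolic actions. The
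blow-ups of Katok and Lewis \cite{KL} show that the conclusion fails without a
dynamical hypothesis.

Our starting point is the work of Schmidt \cite{S}. He proved that $C^2$ volume
preserving weakly hyperbolic actions are ergodic. For a higher rank lattice
action on a torus which lifts to $\R^n$, he combined property (T) with results
of \cite{MQ} (see also \cite{FW}) to get a semiconjugacy to the linear action
on a finite index subgroup. He showed that it is injective if some unstable
foliation is quasi-isometric in the universal cover. He conjectured that this
hypothesis is unnecessary and that a smooth classification holds.
Theorem~\ref{torus} proves the first conjecture in his $C^2$ setting.
Corollary~\ref{nil} proves the second for $C^\infty$ actions, on all
nilmanifolds and without the lifting assumption.

The strongest earlier classification theorems known to us are the following.
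Brown, Rodriguez Hertz and Wang \cite{BRHW} proved smooth rigidity for actions
on nilmanifolds that lift to the universal cover and have an Anosov element.
Lee and Maldonado \cite{LM} recently classified the volume preserving actions
with an Anosov element on arbitrary closed manifolds, for $G$ simple.
Corollary~\ref{nil} contains the $C^\infty$ case of their theorem for groups
with finite center, and extends it to semisimple groups. Damjanovi\'c,
Spatzier, Vinhage and Xu \cite{DSVX} classified volume preserving accessible
actions of $G$ itself under the hypothesis of total partial hyperbolicity,
which concerns a dense set of elements of a Cartan subgroup. Rodriguez Hertz
and Wang \cite{RHW} need no hyperbolicity, but they assume the action is real
analytic, and their model describes an open dense subset of $M$.

Cocycle superrigidity gives a measurable action $\theta$ of the Lie algebra of
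$G$ on the tangent spaces of $M$, and the main task is to show that $\theta$ is
smooth. A priori it is only in $L^p$ for some small $p>0$, so it need not even
be a distribution. In Section~\ref{measure} we show that it can be approximated
to every order by smooth sections outside small sets. Here Zariski density is
used to combine estimates that each concern only some components of $\theta$ in
some directions. (A different use of Zariski density to improve regularity
appears in \cite{GHS}.) In Section~\ref{smooth} the uniform stable foliations
put all leafwise derivatives of $\theta$ in the same $L^p$. The exponent is
then raised step by step with the theorem of Rauch and Taylor, whose use for
weakly hyperbolic actions is due to Schmidt. In Section~\ref{global} we build
from $\theta$ a connection with parallel torsion and curvature. Invariant
connections also produce the models in \cite{LM} and \cite{RHW}, by different
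constructions. Section~\ref{tori} treats $C^2$ actions on tori.

\section{Background}
We collect here the results quoted from elsewhere and a few of their
consequences. Throughout, $M$ is a closed connected Riemannian manifold of
dimension $n>0$ with normalized volume $\mu$. The letter $C$ denotes a constant
that may change from line to line.

\subsection{Partially Hyperbolic Dynamics}
A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are a
continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ and constants
$a>b\ge1$ such that for $t\ge 0$,
$$\|Df^t|_{E^s}\|\le Ca^{-t},\qquad \|Df^{-t}|_{E^u}\|\le Ca^{-t},\qquad
\|Df^{\pm t}|_{E^c}\|\le Cb^t.$$

\begin{Def}
An action of a group on $M$ is \emph{weakly hyperbolic} if there are group
elements $f_1,\dots,f_e$ acting as partially hyperbolic diffeomorphisms whose
stable bundles satisfy $E^s_1+\dots+E^s_e=TM$.
\end{Def}

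Let $f$ be $C^k$ with $2\le k\le\infty$, partially hyperbolic and volume
preserving. Then $E^s$ is H\"older continuous and is tangent to an invariant
foliation with uniformly $C^k$ leaves \cite{BP}, \cite{HPS}. There are
foliation charts in which $\mu$ has a positive continuous density with
continuous first derivatives along the leaves (\cite{NT}; see
\cite[Theorem 2.2]{S}). Let $W(x)$ be the closed ball of a fixed small radius
about $x$ in its leaf, and let $\mu_x$ be its normalized volume. Fubini's
theorem in these charts gives, for measurable $F\ge0$,
\begin{equation}\label{fubini}
C^{-1}\int_M F\,d\mu\le\int_M\int_{W(x)}F\,d\mu_x\,d\mu(x)\le C\int_M F\,d\mu .
\end{equation}
We write $W_i(x)$ for the local leaves of $f_i$. The next two theorems concern
a $C^2$ volume preserving weakly hyperbolic action.

\begin{Thm}[{\cite[Theorem 1.1]{RT}; see \cite[Theorem 2.3]{S}}]\label{RT}
Let $1<q<\infty$ and $F\in L^q(M)$. Suppose that for each $i$ and almost every
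$x$, $F$ agrees almost everywhere on $W_i(x)$ with a $C^1$ function, and that
the resulting leafwise gradient is in $L^q(M)$. Then $F$ is in the Sobolev
space $W^{1,q}(M)$.
\end{Thm}

\begin{Thm}[{\cite[Theorem 3.5]{S}}]\label{ergodic}
The action is ergodic.
\end{Thm}

\subsection{Property (T) and Superrigidity}
From now through Section~\ref{global}, $\Gamma<G$ is a higher rank lattice and
$\rho$ is a $C^\infty$ weakly hyperbolic action of $\Gamma$ on $M$ preserving
$\mu$. We write $\gamma x$ for $\rho(\gamma)x$. Let $\mathbf G$ be the simply
connected real algebraic group with Lie algebra $\g=\mathrm{Lie}(G)$. After
replacing $G$ and $\Gamma$ by finite covers, we may assume that $G$ covers
$\mathbf G(\R)$. Finite dimensional representations of $G$ then come from
$\mathbf G$. The group $\Gamma$ has property (T), and its image in $\mathbf G$
is Zariski dense \cite{Z}. Let $Z$ be the finite kernel of
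$\Gamma\to\mathbf G(\R)$.

A \emph{$\Gamma$-bundle} is a smooth vector bundle $\E\to M$ with a smooth
linear action $A(\gamma,x):\E_x\to\E_{\gamma x}$ covering $\rho$, in which
$Z\cap\ker\rho$ acts trivially. The bundle $TM$ and the product bundle
$M\times\g$ with the adjoint action are examples. The class is closed under
duals, tensor products and passage to the bundle $J^1\E$ of $1$-jets. Each
bundle is given some smooth Euclidean norm. A measurable section $s$ is
\emph{invariant} if $s(\gamma x)=A(\gamma,x)s(x)$ almost everywhere, for each
$\gamma$.

\begin{Thm}[{\cite{Z}, \cite[Theorem 1.4]{FM}}]\label{super}
For each $\Gamma$-bundle $\E$ there are a representation $\tau$ of $G$ on a
Euclidean space $U$, a measurable family of isomorphisms $\xi(x):U\to\E_x$, and
orthogonal maps $c(\gamma,x)$ of $U$ commuting with $\tau(G)$, such that for
all $\gamma\in\Gamma$ and almost all $x$,
\begin{equation}\label{frame}
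A(\gamma,x)\,\xi(x)=\xi(\gamma x)\,\tau(\gamma)\,c(\gamma,x).
\end{equation}
\end{Thm}

The cited theorem applies by Theorem~\ref{ergodic} when $Z$ is trivial. In
general one applies it to the action of $\Gamma/Z$ on $\E/Z\to M/Z$. This is a
vector bundle almost everywhere, since a nontrivial diffeomorphism of finite
order has a null fixed set.

For $\E=TM$ we write $\psi,\sigma,V$ in place of $\xi,\tau,U$. Put
$$\theta^\E_x(X)=\xi(x)\,d\tau(X)\,\xi(x)^{-1}\qquad(X\in\g).$$
By \eqref{frame}, $\theta^\E$ is an invariant section of
$\g^*\otimes\End(\E)$. Let $\omega(x)$ be the largest of the norms of
$\xi(x)^{\pm1}$ and $\psi(x)^{\pm1}$.

For any representation $(\tau,U)$ write $U=U^G\oplus U'$, where $U^G$ is the
space of fixed vectors and $U'$ is its invariant complement. Let $U^-(\gamma)$
be the space of $u$ with $\tau(\gamma)^tu\to0$ as $t\to\infty$; the convergence
is exponential. Fix $g\in\Gamma$ whose hyperbolic Jordan component is
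nontrivial in every simple factor, for instance an $\R$-regular element
\cite{PR}.

\begin{Lem}\label{span}
If $d\ge\dim U$, the condition $\sum_{j=1}^dU^-(\gamma_jg\gamma_j^{-1})=U'$ on
$(\gamma_1,\dots,\gamma_d)\in G^d$ is nonempty and Zariski open. Moreover,
there are a finite set $S\subset\Gamma$ and $\lambda>0$ such that the component
$u'\in U'$ of any $u\in U$ satisfies
$$|u'|\le Ce^{-\lambda t}\max_{\gamma\in S}|\tau(\gamma)^tu|\qquad(t\ge0).$$
\end{Lem}

\begin{proof}
On a nontrivial irreducible summand, the hyperbolic component of $g$ acts
nontrivially and with determinant one. So $U^-(g)$ meets each such summand, and
its translates $\tau(\gamma)U^-(g)=U^-(\gamma g\gamma^{-1})$ span $U'$. At most
$d$ translates are needed, and spanning is a rank condition. Applying this to
$U^*$, we find a finite set $S\subset\Gamma$ such that the spaces
$(U^*)^-(\gamma)$, $\gamma\in S$, span the annihilator of $U^G$. Now use
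$|\ell(u)|\le\|\ell\circ\tau(\gamma)^{-t}\|\,|\tau(\gamma)^tu|$ for
$\ell\in(U^*)^-(\gamma)$.
\end{proof}

\begin{Lem}\label{basic}
Let $\E$ be a $\Gamma$-bundle.
\begin{itemize}
\item[(a)] $\omega\in L^p$ for some $p>0$.
\item[(b)] An invariant section of $\E$ is annihilated by $\theta^\E(\g)$
almost everywhere, and lies in $L^p$ for some $p>0$.
\item[(c)] Equivariant maps of $\Gamma$-bundles intertwine the actions $\theta$
almost everywhere. In particular $\theta^\E$ does not depend on the choice of
$\xi$.
\item[(d)] $V^G=0$. In particular $n\ge2$.
\end{itemize}
\end{Lem}

\begin{proof}
(a) Property (T) and ergodicity give a finite set $S\subset\Gamma$ and
$\epsilon>0$ such that
$\max_{\gamma\in S}\mu(\gamma E\setminus E)\ge\epsilon\mu(E)$ whenever
$\mu(E)\le\frac12$. By \eqref{frame}, an element of $S$ changes $\omega$ by at
most a fixed factor $C$. Hence
$\mu(\omega>R/C)\ge(1+\epsilon)\mu(\omega>R)$ for large $R$, and
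$\mu(\omega>R)$ decays like a power of $R$.

(b) If $s$ is invariant and $w=\xi^{-1}s$, then
$|w(\gamma^tx)|=|\tau(\gamma)^tw(x)|$. By Poincar\'e recurrence this almost
never tends to infinity, so $w(x)$ is annihilated by $(U^*)^-(\gamma)$ for
every $\gamma\in\Gamma$. By Lemma~\ref{span}, $w(x)\in U^G$. Then $|w|$ is
invariant, hence constant, and $|s|\le C\omega$.

(c) Apply (b) to the bundle of homomorphisms, with the induced framing.

(d) Let $P$ be the projection of $V$ to $V^G$ along $V'$. For $v\in E^s_i(x)$,
the norm of $P\psi(f_i^tx)^{-1}Df_i^tv$ does not depend on $t$. It tends to
zero along a sequence of times at which $\omega(f_i^tx)$ is bounded. Thus
$P\psi(x)^{-1}$ vanishes on each $E_i^s(x)$, and $P=0$.
\end{proof}

\subsection{Finite Differences}
For a function $u$ on a domain in $\R^n$, write $T_hu(y)=u(y+h)$ and
$\Delta_h=T_h-1$. We need Whitney's inequality for exponents below one, which
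goes back to Storozhenko \cite{St}.

\begin{Thm}[{\cite[\S2]{DS}, \cite[Appendix]{HN}}]\label{whitney}
Let $0<p\le1$ and $k\ge1$, and let $Q\subset\R^n$ be a cube of diameter $r$.
For $u\in L^p(Q)$ there is a polynomial $P$ of degree less than $k$ with
$$\int_Q|u-P|^p\le C(n,k,p)\,r^{-n}\int_{|h|\le r}
\int_{Q\cap(Q-kh)}|\Delta_h^ku(y)|^p\,dy\,dh .$$
\end{Thm}

The next lemma bounds a difference of a vector valued function in an arbitrary
direction by differences of special components in special directions.

\begin{Lem}\label{array}
For $1\le i\le d$ and $1\le j\le e$ let $U^*_{ij}\subset U^*$ be subspaces such
that $\sum_iU^*_{i,j(i)}=U^*$ for every function $i\mapsto j(i)$. Suppose that
$h=\sum_jv_{ij}$ for each $i$. Let $k\ge1$, and let $u$ be a $U$-valued
function defined on
$$\mathcal P(y)=\Big\{y+\sum_{i,j}m_{ij}v_{ij}\ :\ m_{ij}\in\{0,\dots,ek\}\Big\}.$$
Then
$$|\Delta_h^{dek}u(y)|\le C\max|\Delta^k_{v_{ij}}(\ell\circ u)(z)|,$$
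where the maximum is over all $i,j$, all unit vectors $\ell\in U^*_{ij}$, and
all $z$ with $z,z+v_{ij},\dots,z+kv_{ij}\in\mathcal P(y)$. The constant depends
only on $k$ and the subspaces.
\end{Lem}

\begin{proof}
For each $i$ we have
$\Delta_h=\sum_jT_{v_{i1}}\cdots T_{v_{i,j-1}}\Delta_{v_{ij}}$. When this is
raised to the power $ek$, each term contains some $\Delta_{v_{ij}}$ at least
$k$ times. So $\Delta_h^{ek}=\sum_jR_{ij}\Delta_{v_{ij}}^k$, where the $R_{ij}$
are universal polynomials in $T_{v_{i1}},\dots,T_{v_{ie}}$ and each summand has
degree at most $ek$ in each variable. Multiplying over $i$,
$$\Delta_h^{dek}=\sum_{j(\cdot)}\ \prod_{i=1}^d R_{i,j(i)}\Delta^k_{v_{i,j(i)}}.$$
Fix a term of this sum and a unit vector $\ell\in U^*$. Write
$\ell=\sum_i\ell_i$ with $\ell_i\in U^*_{i,j(i)}$ of bounded norm. The
operators commute, so we may apply the factor $\Delta^k_{v_{i,j(i)}}$ first to
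$\ell_i\circ u$. This gives the bound.
\end{proof}

\section{Smoothness in Measure}\label{measure}
In this section we show that $\theta^\E$ is very well approximated by smooth
sections outside sets of small measure. Weak hyperbolicity enters only through
ergodicity and Lemma~\ref{basic}(d).

We use a finite atlas over which the bundles are trivialized, and we let points
range over compact subsets of the charts whose interiors cover $M$. A statement
that depends on a small parameter $r$ holds at \emph{most} points if the set
where it fails has measure $O(r^b)$ for some $b>0$. If the statement also
involves a vector $h$ with $|h|\le r$, this bound must be uniform in $h$. For
example, for each $\epsilon>0$ we have $\omega\le r^{-\epsilon}$ at most
points.

\begin{Def}
A measurable section $s$ of $\E$ has \emph{order} $\alpha>0$ if for small $r$
there are smooth sections $s_r$ such that $|s-s_r|\le r^\alpha$ at most points
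and $\|s_r\|_{C^j}\le C_jr^{-1-j}$ for all $j\ge0$.
\end{Def}

\begin{Lem}\label{diff}
Let $s\in L^{p_0}$ for some $p_0>0$. Suppose there are $k\ge1$ and $\beta>0$
such that in each chart $|\Delta_h^ks|\le Cr^\beta$ at most points, for
$|h|\le r$. Then $s$ has order $\alpha$ for all $0<\alpha<\beta$.
\end{Lem}

\begin{proof}
By a fixed partition of unity, it suffices to work in one chart. Let the
exceptional sets have measure $O(r^b)$, and choose $p>0$ with
$2p\le\min(p_0,1)$ and $\beta p\le b/2$. The Cauchy--Schwarz inequality on the
exceptional set gives
$$\int|\Delta_h^ks|^p\le Cr^{\beta p}+Cr^{b/2}\le Cr^{\beta p}.$$
Take a cover by cubes $Q$ of diameter $r$ with bounded overlap, and a
subordinate partition of unity with $\|\chi_Q\|_{C^j}\le C_jr^{-j}$.
Theorem~\ref{whitney} gives polynomials $P_Q$ with
$\sum_Q\int_Q|s-P_Q|^p\le Cr^{\beta p}$. Hence $\sum_Q\int_Q|P_Q|^p\le C$. All
quasinorms on polynomials of bounded degree are equivalent, so
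$\sum_Q|Q|\sup_Q|P_Q|^p\le C$. The cubes with $\sup_Q|P_Q|>r^{-1}$ therefore
have total volume $O(r^p)$. Let $s_r$ be the sum of $\chi_QP_Q$ over the other
cubes. It has the required derivative bounds. By Chebyshev's inequality,
$|s-s_r|\le r^\alpha$ outside a set of measure
$O(r^p+r^{p(\beta-\alpha)})$.
\end{proof}

We shall iterate group elements for a time comparable to $\log(1/r)$. Let
$S\subset\Gamma$ be finite. By the chain rule there is $\kappa>1$ such that,
for $\gamma\in S$ and $j\ge0$, the derivatives $D^{j+1}\gamma^t$ and
$D^jA(\gamma^t,\cdot)^{\pm1}$ are bounded in the charts by
$C_j\kappa^{(j+1)t}$. Let $t=t(r)$ be the largest integer with
$\kappa^t\le r^{-1/8}$. Then
\begin{equation}\label{growth}
\|D^{j+1}\gamma^t\|+\|D^jA(\gamma^t,\cdot)^{\pm1}\|\le C_jr^{-(j+1)/8}.
\end{equation}
In particular $\gamma^t$ maps each ball of radius $r^{1/2}$ into a single
chart. Note also that for any $\lambda>0$, $e^{-\lambda t}$ is comparable to a
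positive power of $r$.

The first step is a variant of Brin's proof that Oseledets bundles are H\"older
continuous on large sets \cite{Br}.

\begin{Lem}\label{start}
For each $\Gamma$-bundle $\E$, the section $\theta^\E$ has positive order.
\end{Lem}

\begin{proof}
Take $S$ and $\lambda$ from Lemma~\ref{span} for the representation $\End(U)$,
and choose $b>0$ with $e^{-\lambda t}\le Cr^b$. Put $\epsilon=b/8$ and let
$|h|\le r$. For most $x$ we have $\omega\le r^{-\epsilon}$ at $x$, at $y=x+h$,
and at their images under $\gamma^t$ for all $\gamma\in S$. Put
$B=\xi(y)^{-1}\xi(x)$, using the local trivialization. By \eqref{frame},
$$c(\gamma^t,y)\,\tau(\gamma)^tB\tau(\gamma)^{-t}\,c(\gamma^t,x)^{-1}
=\xi(\gamma^ty)^{-1}A(\gamma^t,y)A(\gamma^t,x)^{-1}\xi(\gamma^tx).$$
By \eqref{growth}, $\|A(\gamma^t,y)A(\gamma^t,x)^{-1}\|\le1+Cr^{5/8}$. Thus
$\|\tau(\gamma)^tB\tau(\gamma)^{-t}\|\le Cr^{-2\epsilon}$ for $\gamma\in S$.
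By Lemma~\ref{span}, $B$ is within $Cr^{b-2\epsilon}$ of an endomorphism
commuting with $\tau(G)$. Since
$$\theta^\E_x(X)-\theta^\E_y(X)=\xi(y)\,[B,d\tau(X)]\,\xi(x)^{-1},$$
we get $|\Delta_h\theta^\E(x)|\le Cr^{b/2}$. Now apply Lemmas~\ref{basic}(b)
and~\ref{diff}.
\end{proof}

\begin{Prop}\label{allorders}
An invariant section $s$ of positive order has every order.
\end{Prop}

\begin{proof}
Let $d=\max(\dim V,\dim U)$. By Lemma~\ref{span}, Lemma~\ref{basic}(d) and
Zariski density, there are conjugates $g_{ij}\in\Gamma$ of $g$, for
$1\le i,j\le d$, such that the spaces
$$V_{ij}=V^-(g_{ij}),\qquad U^*_{ij}=(U^*)^G\oplus(U^*)^-(g_{ij})$$
satisfy $\sum_jV_{ij}=V$ for every $i$, and $\sum_iU^*_{i,j(i)}=U^*$ for every
function $j(\cdot)$. Indeed, these are finitely many nonempty Zariski open
conditions on the $d^2$ conjugating elements. Define $t=t(r)$ for
$S=\{g_{ij}\}$, and fix $0<\eta\le\frac1{10}$ such that
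$|\sigma(g_{ij})^tv|\le Cr^{3\eta}|v|$ for $v\in V_{ij}$. We will show that if
$s$ has order $\alpha$, then it has order $\alpha(1+\eta/2)$. As $\eta$ does
not depend on $\alpha$, this suffices.

Let $s'=s_{r^{1+\eta}}$ be the approximation at the finer scale $r^{1+\eta}$,
and pull it back:
$$s_{ij}(z)=A(g_{ij}^t,z)^{-1}s'(g_{ij}^tz).$$
Let $Y$ be the set of $z$ at which the invariance equations for $s$ hold and
$|s-s'|(g_{ij}^tz)\le r^{\alpha(1+\eta)}$ for all $i,j$. Since $\mu$ is
invariant, $\mu(M\setminus Y)=O(r^b)$ for some $b>0$. Fix $\epsilon>0$ with
$$4\epsilon<\eta,\qquad4\epsilon<\alpha\eta,\qquad3n\epsilon<b,$$
and fix an integer $k$ with $k\eta-2\ge\alpha(1+\eta)$.

Divide a chart into cubes of side $r$. Call a cube $Q$ \emph{good} if it
contains a point $x$ at which \eqref{frame} holds for $\E$ and $TM$, and such
that $\omega\le r^{-\epsilon}$ at $x$ and at all $g_{ij}^tx$. Most points lie
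in good cubes. Fix a good cube and such a point $x$, and let $B_Q$ be the ball
of radius $r^{1-3\epsilon}$ about $x$. Given $|h|\le r$, write for each $i$
$$h=\sum_jv_{ij},\qquad v_{ij}\in\psi(x)V_{ij},\qquad
|\psi(x)^{-1}v_{ij}|\le Cr^{1-\epsilon}.$$
Then $|v_{ij}|\le Cr^{1-2\epsilon}$. We make two estimates on $B_Q$. In both we
fix $i,j$ and write $\gamma=g_{ij}^t$ and $v=v_{ij}$.

First, $s_{ij}$ is very flat in the direction $v$. By \eqref{frame},
$|D\gamma(x)v|\le Cr^{1+3\eta-2\epsilon}$. By \eqref{growth}, moving the base
point within $B_Q$ changes $D\gamma\cdot v$ by at most $Cr^{7/4-5\epsilon}$. So
$|\partial_v\gamma|\le Cr^{1+2\eta}$ on $B_Q$. For $m\ge2$, \eqref{growth}
gives $|\partial_v^m\gamma|\le C_mr^{4m/5}$. Hence
$$|\partial_v^m\gamma|\le C_mr^{1+\eta}\,r^{m\eta}\qquad\text{for all }m\ge1.$$
Since $\|s'\|_{C^l}\le C_lr^{-(1+\eta)(1+l)}$, the chain rule gives
$|\partial_v^m(s'\circ\gamma)|\le C_mr^{m\eta-1-\eta}$ for $m\ge0$. Also
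$|\partial_v^mA(\gamma,\cdot)^{-1}|\le C_mr^{m\eta-1/8}$ by \eqref{growth}.
Therefore
\begin{equation}\label{flat}
|\partial_v^ks_{ij}|\le Cr^{k\eta-2}\le Cr^{\alpha(1+\eta)}\quad\text{on }B_Q.
\end{equation}

Second, certain components of $s_{ij}$ are very close to those of $s$. Let
$\ell\in U^*_{ij}$ be a unit vector. Then $\ell\circ\tau(\gamma)^{-1}$ is
bounded, so \eqref{frame} gives
$\|\ell\,\xi(x)^{-1}A(\gamma,x)^{-1}\|\le Cr^{-\epsilon}$. By \eqref{growth},
the same bound holds with $A(\gamma,z)$ in place of $A(\gamma,x)$, for all
$z\in B_Q$. For $z\in Y$ we have
$(s-s_{ij})(z)=A(\gamma,z)^{-1}(s-s')(\gamma z)$, and so
\begin{equation}\label{close}
|\ell\,\xi(x)^{-1}(s-s_{ij})|\le Cr^{\alpha(1+\eta)-\epsilon}
\quad\text{on }B_Q\cap Y.
\end{equation}

Now apply Lemma~\ref{array}, with $e=d$, to $u(z)=\xi(x)^{-1}s(z)$. For
$y\in Q$ and $r$ small, $\mathcal P(y)\subset B_Q$. If also
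$\mathcal P(y)\subset Y$, then \eqref{flat} and \eqref{close} give
$|\Delta_h^{d^2k}u(y)|\le Cr^{\alpha(1+\eta)-\epsilon}$, and hence
\begin{equation}\label{gain}
|\Delta_h^{d^2k}s(y)|\le Cr^{\alpha(1+\eta)-2\epsilon}.
\end{equation}
The vectors $v_{ij}$ do not depend on $y\in Q$. So the set of $y\in Q$ with
$\mathcal P(y)\not\subset Y$ has measure at most $C\mu(B_Q\setminus Y)$. Each
point lies in at most $Cr^{-3n\epsilon}$ of the balls $B_Q$, so these sets have
total measure $O(r^{b-3n\epsilon})$. Thus \eqref{gain} holds at most points.
Since $\alpha(1+\eta)-2\epsilon>\alpha(1+\eta/2)$, Lemmas~\ref{basic}(b)
and~\ref{diff} finish the proof.
\end{proof}

\section{Invariant Sections are Smooth}\label{smooth}
The results so far allow singularities such as $|x|^{-1}$. We now use the
uniform stable foliations to exclude them. The point is that such a singularity
makes high derivatives less integrable than the function, whereas the dynamics
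makes them equally integrable.

Let $f$ be one of $f_1,\dots,f_e$, with local stable leaves $W(x)$. For a
section $u$ of $\E$, let $\|u\|_{k,x}$ be the largest of the supremum norms on
$W(x)$ of its leafwise covariant derivatives of orders $0,\dots,k$. Here we use
any smooth connection on $\E$ and the Levi-Civita connection of the leaf. Write
$\gamma^*u(y)=A(\gamma,y)^{-1}u(\gamma y)$. We begin with an inequality of
Lasota--Yorke type.

\begin{Lem}\label{LY}
For each sufficiently large $k$ there are a positive power $F$ of $f$ and
constants $\delta,C>0$ such that
$$\|F^*u\|_{k,x}\le\tfrac12\|u\|_{k,Fx}+C\sup_Y|F^*u|$$
for all smooth sections $u$, all $x\in M$, and all $Y\subset W(x)$ with
$\mu_x(Y)\ge1-\delta$.
\end{Lem}

\begin{proof}
Let $\kappa$ bound $\|A(f,\cdot)^{-1}\|$, and let $a^{-1}$ be the contraction
rate of $E^s$. Take $k$ with $\kappa a^{-k}<1$. Let $F=f^m$ with $m$ so large
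that $FW(x)\subset W(Fx)$ for all $x$, and put $w=F^*u$. In the $k$-th
derivative of $w$, the term containing the $k$-th derivative of $u$ is at most
$C_k(\kappa a^{-k})^m\|u\|_{k,Fx}$. Fix $m$ so that this coefficient is at most
$\frac14$. The other terms contain lower derivatives of $u$ on $FW(x)$, and
these are bounded by a multiple of $\|w\|_{k-1,x}$. Thus
$$\|w\|_{k,x}\le\tfrac14\|u\|_{k,Fx}+C_1\|w\|_{k-1,x}.$$
By interpolation,
$C_1\|w\|_{k-1,x}\le\frac14\|w\|_{k,x}+C_2\|w\|_{0,x}$, uniformly in $x$. If
$\delta$ is small, then $Y$ is so dense in $W(x)$ that
$C_2\|w\|_{0,x}\le\frac14\|w\|_{k,x}+C_2\sup_Y|w|$. The lemma follows.
\end{proof}

\begin{Prop}\label{leafwise}
Let $s$ be an invariant section of positive order, and suppose that $s\in L^p$,
where $0<p<\infty$. For each $k$ there is $\Phi\in L^p(M)$ such that for almost
every $x$, $s$ agrees almost everywhere on $W(x)$ with a $C^k$ section of norm
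$\|s\|_{k,x}\le\Phi(x)$.
\end{Prop}

\begin{proof}
We may assume $k$ is large. Take $F$ and $\delta$ from Lemma~\ref{LY} for
$k+1$, and let $\kappa\ge1$ bound $\|A(F,\cdot)^{-1}\|$. For large integers $t$
put $r=e^{-\epsilon t}$, where $\epsilon>0$ is so small that
$2^{-t}r^{-k-2}\to0$. Choose $\alpha$ so large that
$\kappa^tr^\alpha\le2^{-t}$. By Proposition~\ref{allorders}, $s$ has order
$\alpha$. Let $s_r$ be the approximations and let $E_t=\{|s-s_r|>r^\alpha\}$.
Then $\mu(E_t)$ decays exponentially in $t$.

For $0\le j\le t$ put $u_{t,j}=(F^{t-j})^*s_r$. As $s$ is invariant,
$|u_{t,j}-s|\le2^{-t}$ almost everywhere outside $F^{j-t}E_t$. By
\eqref{fubini}, the set of $x$ with $\mu_{F^jx}(F^{j-t}E_t)>\delta/2$ for some
$j<t$ has measure at most $Ct\mu(E_t)$. By the Borel--Cantelli lemma, almost
every $x$ lies in only finitely many of these sets.

Put $I(x)=(\int|s|^p\,d\mu_x)^{1/p}$, which is in $L^p$ by \eqref{fubini}. We
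have $|s|\le(2/\delta)^{1/p}I(x)$ on $W(x)$ outside a set of $\mu_x$-measure at
most $\delta/2$. So for almost every $x$, all large $t$ and all $j<t$,
Lemma~\ref{LY} gives
$$\|u_{t,j}\|_{k+1,F^jx}\le\tfrac12\|u_{t,j+1}\|_{k+1,F^{j+1}x}+C(1+I(F^jx)).$$
Iterating, and using $2^{-t}\|s_r\|_{C^{k+1}}\to0$, we find
$$\limsup_{t\to\infty}\|u_{t,0}\|_{k+1,x}\le
\Phi(x):=C\sum_{j\ge0}2^{-j}\big(1+I(F^jx)\big).$$
Since $F$ preserves $\mu$, $\Phi\in L^p$. (For $p<1$, use the subadditivity of
$\|\cdot\|_{L^p}^p$.) Finally $u_{t,0}\to s$ almost everywhere, again by the
Borel--Cantelli lemma, and hence almost everywhere on almost every $W(x)$. The
Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

To apply Theorem~\ref{RT} when $p<1$, we pass to a small power of $|s|$. The
following lemma is a weak form of estimates of Colombini, Jannelli and Spagnolo
\cite{CJS} and of Ghisi and Gobbino \cite{GG}. We include the short proof.

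\begin{Lem}\label{root}
Let $\beta>0$, $q\ge1$ and $k\ge2$ satisfy $\beta q>q-1+1/k$. Every positive
$C^k$ function $u$ on a closed Euclidean ball $B$ satisfies
$$\int_B|\nabla(u^\beta)|^q\le C\|u\|_{C^k(B)}^{\beta q},$$
where $C$ does not depend on $u$.
\end{Lem}

\begin{proof}
By homogeneity and Fubini's theorem, it suffices to treat a function with
$\|u\|_{C^k}\le1$ on an interval of bounded length. For $0<\epsilon\le1$, cut
the interval into at most $C\epsilon^{-1/k}$ pieces of length at most
$\epsilon^{1/k}$. On each piece, a Taylor polynomial $P$ of degree $k-1$
satisfies $|u-P|\le\epsilon$ and $\int|u'-P'|\le\epsilon$. Moreover
$\int_{\{|P|\le2\epsilon\}}|P'|\le4k\epsilon$, because $P$ has at most $k$
intervals of monotonicity. Summing over the pieces gives
$\int_{\{u\le\epsilon\}}|u'|\le C\epsilon^{1-1/k}$. As $|u'|\le1$,
$$\int_{\{\epsilon/2<u\le\epsilon\}}u^{(\beta-1)q}|u'|^q\le
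C\epsilon^{\beta q-q+1-1/k}.$$
The exponent is positive, so we may sum over $\epsilon=1,\frac12,\frac14,\dots$
\end{proof}

\begin{Thm}\label{regular}
An invariant section $s$ of positive order agrees almost everywhere with a
$C^\infty$ section. In particular $\theta^\E$ is smooth for every
$\Gamma$-bundle $\E$.
\end{Thm}

\begin{proof}
We first show that $s\in W^{1,p}$ for all $1<p<\infty$. By
Lemma~\ref{basic}(b), $s\in L^p$ for some $p>0$. Choose $1<q<2$ and $k\ge2$
with $q-1+1/k<p/2$, and put $\beta=p/(2q)$. The function $F=(1+|s|^2)^\beta$ is
in $L^q$. For each of the foliations, Proposition~\ref{leafwise} and
Lemma~\ref{root} show that the leafwise gradient of $F$ satisfies
$$\int_{W_i(x)}|\nabla F|^q\,d\mu_x\le C(1+\Phi(x))^p.$$
So this gradient is in $L^q(M)$ by \eqref{fubini}, and $F\in W^{1,q}$ by
Theorem~\ref{RT}. The Sobolev embedding gives $F\in L^{qn/(n-1)}$, that is,
$s\in L^{pn/(n-1)}$. Repeating this, $s$ lies in every $L^p$ with $p<\infty$.
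By Proposition~\ref{leafwise} its leafwise first derivatives do too.
Theorem~\ref{RT}, applied to the components of $s$, proves the claim.

The weak $1$-jet $j^1s$ is therefore defined, and it is an invariant section of
$J^1\E$. We show that it has positive order. By Proposition~\ref{allorders},
$s$ has order $7$. Comparing $s$ with its approximation at scale $r^{1/2}$ gives
\begin{equation}\label{eight}
|\Delta_h^8s|\le Cr^3\quad\text{at most points, for }|h|\le r.
\end{equation}
Let $v$ be a coordinate vector, let $L(z)$ be the Taylor polynomial of degree
$7$ of $\log z$ at $z=1$, and put $D_r=r^{-1}L(T_{rv})$. Then
$D_rs\to\partial_vs$ in $L^2$ as $r\to0$. Since $(z-1)^8$ divides
$L(z^2)-2L(z)$, \eqref{eight} gives $|D_{2r}s-D_rs|\le Cr^2$ at most points.
Summing over the scales $2^{-j}r$, we get $|D_rs-\partial_vs|\le Cr^2$ at most
points. Together with \eqref{eight}, this gives
$|\Delta_h^8\partial_vs|\le Cr^2$ at most points. So $j^1s$ has positive order
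by Lemma~\ref{diff}.

Both steps now apply to $j^1s$. By induction $s\in W^{k,p}$ for all $k$ and
$p$, so $s$ is smooth. The last assertion follows from Lemma~\ref{start}.
\end{proof}

\begin{Cor}\label{trivial}
For every $x\in M$, $\theta^\E_x$ is a representation of $\g$ isomorphic to
$d\tau$. The bundle $\E$ has smooth local trivializations in which $\theta^\E$
is constant.
\end{Cor}

\begin{proof}
By continuity each $\theta_x^\E$ is a representation. It defines an action of
the simply connected compact form of $\g\otimes\mathbb C$ on
$\E_x\otimes\mathbb C$, depending smoothly on $x$. Average the isomorphisms
$\E_{x_0}\to\E_x$ given by any local trivialization over this compact group,
and take real parts. The result is a smooth family of intertwiners which is the
identity at $x=x_0$, and so is invertible near $x_0$. Since $M$ is connected,
the isomorphism type of $\theta^\E_x$ is constant.
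\end{proof}

\section{Global Rigidity}\label{global}
In this section we pass from the smooth tensor $\theta=\theta^{TM}$ to a
homogeneous structure on the universal cover $\widetilde M$. We first specify
the models.

\begin{Def}
Let $H$ be a Lie group with finitely many components, $K<H$ a compact subgroup,
and $\Lambda<H$ a discrete subgroup acting freely and cocompactly on $H/K$. A
diffeomorphism of $\Lambda\backslash H/K$ is \emph{affine} if it is induced by
a map $hK\mapsto b\Psi(h)K$, where $b\in H$ and $\Psi$ is an automorphism of
$H$ preserving $K$. An action is \emph{affine} if every group element acts by
an affine diffeomorphism.
\end{Def}

\begin{Lem}\label{connection}
There is a smooth $\Gamma$-invariant connection $\nabla$ on $TM$ for which each
tensor field $\theta(X)$, $X\in\g$, is parallel.
\end{Lem}

\begin{proof}
View a connection as a splitting of $J^1TM\to TM$. Let
$\mathcal C_x\subset\Hom(T_xM,J^1_xTM)$ be the set of splittings at $x$ for
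which all $\theta(X)$ have zero covariant derivative at $x$. By
Corollary~\ref{trivial}, these sets form a smooth bundle $\mathcal C$ of
nonempty affine spaces. It is modelled on $T^*M\otimes\mathcal Z$, where
$\mathcal Z\subset\End(TM)$ is the commutant of $\theta(\g)$. It is
$\Gamma$-invariant because $\gamma_*\theta(X)=\theta(\Ad(\gamma)X)$. The linear
span of $\mathcal C$ is thus a $\Gamma$-bundle $\E$ with an equivariant exact
sequence
$$0\to T^*M\otimes\mathcal Z\to\E\to M\times\R\to0,$$
in which $\mathcal C$ is the preimage of $1$.

By Lemma~\ref{basic}(c) and Theorem~\ref{regular}, this is an exact sequence of
$\g$-modules over every point. The action of $\g$ on $\mathcal Z$ and on $\R$
is trivial. By Lemma~\ref{basic}(d), $T^*_xM\otimes\mathcal Z_x$ therefore has
no nonzero invariant vector. By complete reducibility, $\mathcal C_x$ contains
exactly one $\g$-invariant point. This point depends smoothly on $x$ by
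Corollary~\ref{trivial}, and the resulting connection is $\Gamma$-invariant by
uniqueness.
\end{proof}

Let $\sigma_x:G\to\GL(T_xM)$ be the representation with derivative $\theta_x$.
For $a\in G$, the tensor field $\sigma(a):x\mapsto\sigma_x(a)$ is a product of
exponentials of fields $\theta(X)$, so it is parallel. Let $\m$ be the
measurable Riemannian metric for which each $\psi(x)$ is an isometry. By
\eqref{frame},
\begin{equation}\label{metric}
\gamma^*\m=\sigma(\gamma)^*\m\qquad(\gamma\in\Gamma).
\end{equation}

\begin{Lem}\label{parallel}
The metric $\m$ agrees almost everywhere with a smooth parallel metric.
\end{Lem}

\begin{proof}
We use the Hopf argument. Let $f$ be one of the $f_i$. The bundle maps
$Df^t\circ\sigma(f)^{-t}$ commute with parallel transport, and by
\eqref{metric} they are isometries of $\m$ on a conull invariant set. Choose
increasing compact sets $\Omega_j$ with $\mu(\Omega_j)\to1$ on which $\m$ is
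continuous. By the ergodic theorem, for almost every point the frequency of
visits to $\Omega_j$ exists and tends to $1$ as $j\to\infty$. Let $x,y$ be two
such points of the conull set, joined by a path in a stable leaf. For some $j$
there are infinitely many $t$ with $f^tx,f^ty\in\Omega_j$. Parallel transport
along the path distorts $\m$ exactly as much as transport along its image under
$f^t$. The lengths of these images tend to zero, so the distortion disappears
in the limit along those times. Hence the original transport is an isometry.

By \eqref{fubini}, on almost every $W_i(x)$ the metric $\m$ therefore agrees
almost everywhere with a smooth field that is parallel along the leaf. So
$\log|\m|$ has bounded leafwise gradients, where the norm is that of the
background metric. It lies in every $L^q$, $q<\infty$, by Lemma~\ref{basic}(a).
By Theorem~\ref{RT} and the Sobolev embedding it is bounded. The components of
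$\m$ then have bounded leafwise gradients, so $\m\in W^{1,q}$ for some $q>n$.
Its continuous representative is differentiable almost everywhere, and the
classical and weak derivatives agree. At almost every point, $\nabla\m$
vanishes on each $E_i^s$, and hence vanishes. The weak equation $\nabla\m=0$
has smooth coefficients, so $\m$ is smooth. Being parallel, it is positive
definite everywhere.
\end{proof}

\begin{Lem}\label{curvature}
The torsion and curvature of $\nabla$ are parallel and are annihilated by
$\theta(\g)$.
\end{Lem}

\begin{proof}
Let $s$ be either tensor. Both $s$ and $\nabla s$ are smooth and
$\Gamma$-invariant, so by Lemma~\ref{basic}(b) both are annihilated by
$\theta(\g)$. For $\nabla s$ this says that the map $v\mapsto\nabla_vs$ on
$T_xM$ is $\g$-equivariant. Differentiating $\theta(X)s=0$ shows that its
values are $\g$-invariant. By Lemma~\ref{basic}(d), $T_xM$ has no nonzero
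trivial quotient, so the map is zero.
\end{proof}

\begin{Thm}\label{main}
Let $\Gamma$ be a higher rank lattice and let $\rho$ be a $C^\infty$ volume
preserving weakly hyperbolic action of $\Gamma$ on a closed connected manifold
$M$. Then there is a $C^\infty$ diffeomorphism from $M$ to a double coset space
$\Lambda\backslash H/K$ which conjugates $\rho$ to an affine action.
\end{Thm}

\begin{proof}
Lift $\nabla$, $\m$ and $\theta$ to $\widetilde M$. Geodesics of $\nabla$ have
constant speed for $\m$ and $M$ is compact, so $\nabla$ is complete. Consider a
simply connected manifold with a complete connection whose torsion and
curvature are parallel. By \cite[Chapter VI, \S7]{KN}, every linear isomorphism
between two of its tangent spaces that respects torsion and curvature is the
derivative of a unique connection preserving diffeomorphism.

Let $H$ be the group of diffeomorphisms of $\widetilde M$ preserving $\nabla$,
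$\m$ and each $\theta(X)$. It is a closed subgroup of the isometry group of
$\m$. By Lemma~\ref{curvature} and the theorem just quoted, parallel transport
along any path is the derivative of a connection preserving diffeomorphism.
This diffeomorphism preserves every parallel tensor, so it lies in $H$. Thus
$H$ is transitive, and $\widetilde M=H/K$, where $K$ is the compact stabilizer
of a point $o$. As $H/K$ is connected, $H$ has finitely many components. The
deck group $\Lambda$ lies in $H$, so $M=\Lambda\backslash H/K$.

Let $\tilde\gamma$ be a lift of $\rho(\gamma)$, and let $h\in H$. Then
$\tilde\gamma^{-1}h\tilde\gamma$ preserves $\nabla$ and each $\theta(X)$, and
hence preserves $\sigma(\gamma)$. It also preserves
$\gamma^*\m=\sigma(\gamma)^*\m$, and hence preserves $\m$. So $\tilde\gamma$
normalizes $H$. Choose $b\in H$ with $bo=\tilde\gamma o$, and let $\Psi$ be
conjugation by $b^{-1}\tilde\gamma$. Then $\Psi$ is an automorphism of $H$
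preserving $K$, and $\tilde\gamma(ho)=b\Psi(h)o$.
\end{proof}

We next identify the model in two cases. The use of the nilradical parallels
the argument of \cite{LM} for Anosov actions.

\begin{Cor}\label{nil}
Let $\rho$ be as in Theorem~\ref{main}. If $\pi_1(M)$ is amenable, or if some
$\rho(\gamma)$ is Anosov, then $\rho$ is smoothly conjugate to an affine action
on an infranilmanifold. If $M$ is a torus or a nilmanifold, then $\rho$ is
conjugate to an affine action on $M$ by a $C^\infty$ diffeomorphism homotopic
to the identity.
\end{Cor}

\begin{proof}
For $a\in G$, the map $\sigma_o(a)$ respects torsion and curvature by
Lemma~\ref{curvature}. It therefore extends to a connection preserving
diffeomorphism of $\widetilde M$ fixing $o$. This diffeomorphism normalizes
$H$, by the argument given for $\tilde\gamma$, and it commutes with $K$. So $G$
acts on the Lie algebra $\mathfrak h$ by automorphisms, trivially on
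$\mathfrak k$, with $\mathfrak h/\mathfrak k\cong V$. Since $V^G=0$, we have
$\mathfrak h^G=\mathfrak k$.

Let $\mathfrak r$ and $\mathfrak n$ be the radical and the nilradical of
$\mathfrak h$. Derivations of $\mathfrak h/\mathfrak r$ are inner, so $\g$ acts
on it through a homomorphism $\iota:\g\to\mathfrak h/\mathfrak r$. We claim
that $\iota=0$. If the cocompact lattice $\Lambda$ is amenable, then so is $H$.
Then $\mathfrak h/\mathfrak r$ is compact, and the claim follows. If
$\iota\ne0$, then the adjoint representation of a simple factor of $\g$ occurs
in $\mathfrak h$, and hence in $V$. Every $\sigma(\gamma)$ then has an
eigenvalue of modulus one. By \eqref{metric}, some nonzero tangent vector has a
bounded orbit under $D\rho(\gamma)$, so $\rho(\gamma)$ is not Anosov. This
proves the claim in both cases.

Every derivation of $\mathfrak h$ maps $\mathfrak r$ into $\mathfrak n$
\cite[Chapter III, Theorem 7]{J}. By complete reducibility, $G$ therefore acts
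trivially on $\mathfrak h/\mathfrak n$, and
$\mathfrak h=\mathfrak n+\mathfrak k$. So the nilradical $N$ of $H$ is
transitive on $\widetilde M$. The stabilizer $N\cap K$ is a compact subgroup of
a connected nilpotent Lie group. It is thus central in $N$, so it acts
trivially on $\widetilde M$ and is trivial. Hence $\widetilde M=N$ and
$H=N\rtimes K$, and $M$ is an infranilmanifold \cite{A}. The lifts
$\tilde\gamma$ normalize $N$, so they are affine maps of $N$.

Every isomorphism between fundamental groups of infranilmanifolds is induced by
an affine diffeomorphism \cite{LR}. Composing the conjugacy with such a map
gives the last statement.
\end{proof}

{\bf Remark}: Two hypotheses remain in Theorem~\ref{main}. The proof uses
derivatives of all orders, so it does not recover the $C^{2+\eta}$ case of
\cite{LM}, and it gives no classification of $C^2$ actions on general
manifolds. We also do not know whether the invariant volume is automatic; for
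Anosov actions this question is raised in \cite{LM}.

\section{$C^2$ Actions on Tori}\label{tori}
We end with the setting of \cite{S}, where Lemma~\ref{array} gives a short
argument that needs little regularity. Let $\rho$ be a $C^2$ volume preserving
weakly hyperbolic action of a higher rank lattice $\Gamma$ on $\T^n$ which
lifts to $\R^n$. Let $\pi:\Gamma\to\GL(n,\Z)$ be the induced action on the
fundamental group.

\begin{Thm}[{\cite[Theorem 5.2 and Corollary 5.3]{S}}]\label{semi}
The representation $\pi$ is unbounded on every nonzero invariant subspace of
$\R^n$. There is a continuous map $\phi:\T^n\to\T^n$, homotopic to the
identity, with $\phi\circ\rho(\gamma)=\pi(\gamma)\circ\phi$ for all $\gamma$ in
a finite index subgroup.
\end{Thm}

\begin{Thm}\label{torus}
The map $\phi$ is a $C^{1+\beta}$ diffeomorphism for some $\beta>0$.
\end{Thm}

\begin{proof}
Pass to a finite index subgroup on which $\phi$ is equivariant and for which
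$\pi(\Gamma)$ has connected Zariski closure. Replace the $f_j$ by powers lying
in this subgroup. Let $u:\R^n\to\R^n$ be a lift of $\phi$, so that
$u-\mathrm{id}$ is periodic. For any lift $\tilde\gamma$ of $\rho(\gamma)$,
\begin{equation}\label{equivariant}
u(\tilde\gamma x)-u(\tilde\gamma y)=\pi(\gamma)(u(x)-u(y)).
\end{equation}

First, $u$ is H\"older continuous. By Theorem~\ref{semi}, no nonzero vector has
a bounded $\pi$-orbit. By compactness of the unit sphere, there is a finite set
$S\subset\Gamma$ with $\max_{\gamma\in S}|\pi(\gamma)w|\ge2|w|$ for all $w$.
Let $\kappa>1$ be a Lipschitz constant for the elements of $S$. Applying
\eqref{equivariant} to a suitable word of length $t$ shows that
$|u(x)-u(y)|\le C2^{-t}$ whenever $|x-y|\le\kappa^{-t}$.

Let $V_j$ be the contracting subspace of $\pi(f_j)$. The intersection of all
$\Gamma$-translates of $V_j$ is an invariant subspace contracted by $\pi(f_j)$.
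It is zero, since by property (T) all determinants on it have modulus one. So
the translates of the annihilator $V_j^\perp$ span $(\R^n)^*$. Put
$U_{ij}^*=(\pi(\gamma_i)V_j)^\perp$ for $\gamma_1,\dots,\gamma_n\in\Gamma$. For
a given function $j(\cdot)$ we can achieve $\sum_iU^*_{i,j(i)}=(\R^n)^*$ by
choosing the $\gamma_i$ one at a time, raising the dimension of the sum at each
step until it is $n$. This is a Zariski open condition, so some choice works
for all $j(\cdot)$ at once.

Let $E_{ij}$ be the stable bundle of $\gamma_if_j\gamma_i^{-1}$. Then
$\sum_jE_{ij}=T\T^n$ for each $i$, and these bundles are $\beta$-H\"older for
some $0<\beta<1$. By \eqref{equivariant}, if $\ell\in U_{ij}^*$ then
$\ell\circ u$ is constant on the lifted leaves of $E_{ij}$.

Suppose that $u$ is $\alpha$-H\"older with $0<\alpha\le1$. Given $y$ and a
small vector $h$, write $h=\sum_jv_{ij}$ with $v_{ij}\in E_{ij}(y)$ and
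$|v_{ij}|\le C|h|$. If $|z-y|\le C|h|$, then near $z$ the leaf of $E_{ij}$
through $z$ is a graph over $z+E_{ij}(y)$ of slope $O(|h|^\beta)$. So it passes
within $C|h|^{1+\beta}$ of $z+v_{ij}$, and
$$|\Delta_{v_{ij}}(\ell\circ u)(z)|\le C|h|^{\alpha(1+\beta)}
\qquad(\ell\in U^*_{ij},\ |\ell|=1).$$
Lemma~\ref{array} with $k=1$ gives
$|\Delta_h^{ne}u|\le C|h|^{\alpha(1+\beta)}$. By the description of H\"older
spaces by differences \cite[\S2.5.12]{T}, $u$ is of class $C^{\alpha(1+\beta)}$,
provided this exponent is not $1$. We can avoid that value by decreasing
$\alpha$ slightly. After finitely many steps $u$ is Lipschitz, and one more
step shows that it is $C^{1+\beta}$.

The absolute value of the Jacobian of $\phi$, taken with respect to $\mu$ and
Haar measure, is now a continuous invariant function. It is constant by
Theorem~\ref{ergodic}, and it is nonzero because $\phi$ has degree one. So
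$\phi$ is a covering map of degree one, and hence a diffeomorphism.
\end{proof}

\end{document}
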